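\documentclass[11pt,reqno]{amsart}
\usepackage{amsthm,amssymb,amsmath}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\LE}{\lambda_{L}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\ep}{\varepsilon}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\hol}{\operatorname{hol}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\SF}{\operatorname{sf}}
\newcommand{\sig}{\operatorname{sig}}
\newcommand{\CS}{\mathrm{CS}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem1}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
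\numberwithin{equation}{section}

\title[The Casson--Walker--Lescop invariant and flat connections]{The Casson--Walker--Lescop Invariant as a Count of Flat Connections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend Taubes' gauge theoretic description of the Casson invariant to every $U(2)$-bundle over every closed oriented $3$-manifold: the Lescop invariant is recovered from the signed count of irreducible perturbed flat connections, corrected by rho invariants of the reducible ones. For rational homology spheres this proves the conjecture of Daemi and Miller Eismeier which expresses the Casson--Walker invariant through the Euler characteristic of instanton Floer homology. The proof rests on a surgery formula that holds in the presence of reducible connections.
\end{abstract}

\maketitle

\section{Introduction}
The Casson invariant of integral homology spheres \cite{AM} was extended to rational homology spheres by Walker \cite{WA}, and to all closed oriented $3$-manifolds by Lescop \cite{LE}. Taubes \cite{CT} identified twice the Casson invariant with a signed count of flat connections, which is the Euler characteristic of instanton Floer homology \cite{F1}. Poudel \cite{PO} found such a description of the Lescop invariant $\LE(M)$ when $b_1(M)\ge 1$, using certain admissible bundles. These are $U(2)$-bundles $P$ for which $c_1(P)$ is odd on some surface, so that no flat connection is reducible. He left two questions open: whether every admissible bundle gives the same answer, and what happens for rational homology spheres, where reducible connections cannot be avoided.

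We answer both questions by treating all manifolds and all bundles at once. Perturb the Chern--Simons function of $P$ slightly, so that its critical points become non-degenerate, and put
\[
\Lambda(M,P)\;=\;\sum_{A}\ep(A)\;+\;\frac14\,\sum_{r}\ep(r)\,\rho(r).
\]
The first sum is over the irreducible critical points. The second is over the critical points equipped with a parallel line subbundle of $P$. The sign $\ep$ is given by spectral flow, and $\rho(r)$ is an Atiyah--Patodi--Singer rho invariant plus the change in signature caused by the perturbation. See Section \ref{inst} for the definitions.

\begin{theorem1}
Let $P$ be any $U(2)$-bundle over a closed oriented connected $3$-manifold $M$. Then $\Lambda(M,P)$ is independent of the metric and the perturbation, and
\begin{align*}
\LE(M)&=\tfrac12\,\Lambda(M,P) &&\text{if } b_1(M)\ne 1,\\
\LE(M)&=\tfrac12\,\Lambda(M,P)-\tfrac1{12}\,|\Tor H_1(M)| &&\text{if } b_1(M)=1,\ P \text{ admissible},\\
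\LE(M)&=\tfrac12\,\Lambda(M,P)+\tfrac1{6}\,|\Tor H_1(M)| &&\text{if } b_1(M)=1,\ P \text{ not admissible}.
\end{align*}
\end{theorem1}

For a rational homology sphere, Daemi and Miller Eismeier \cite{DM}, building on \cite{ME}, defined irreducible instanton homology groups $I_*(M,P,\sigma)$. They depend on the perturbation through its signature data $\sigma$, a function on the set of abelian flat connections. In these terms the theorem reads as follows, with $\lambda_W$ the Casson--Walker invariant in Walker's normalization.

\begin{cor}\label{Cor:QHS}
For every rational homology sphere $M$, every $U(2)$-bundle $P$ over $M$ and all signature data $\sigma$,
\[
\chi(I_*(M,P,\sigma))+\frac14\sum_{\alpha}\big(\rho(\ad\alpha)+\sigma(\alpha)\big)\;=\;2\,\LE(M)\;=\;|H_1(M)|\cdot\lambda_W(M),
\]
where $\alpha$ runs over the non-central abelian flat connections.
\end{cor}

The left hand side divided by $|H_1(M)|$ is, in our sign conventions, the instanton Casson--Walker invariant $\lambda_I$ of \cite[Section 7.2]{DM}. Corollary \ref{Cor:QHS} thus proves Conjecture 7.7 of that paper, which was checked there for integral homology spheres and lens spaces. The admissible case of the theorem proves Poudel's conjecture that the choice of bundle is irrelevant even when $H_1(M)$ has $2$-torsion; for a parity result in this direction see \cite{SS}.

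\begin{cor}\label{Cor:adm}
For every admissible bundle $P$ over $M$,
\begin{align*}
\LE(M)&=-\tfrac12\,\chi(I_*(M,P))-\tfrac1{12}\,|\Tor H_1(M)| &&\text{if } b_1(M)=1,\\
\LE(M)&=\tfrac12\,(-1)^{b_1(M)}\,\chi(I_*(M,P)) &&\text{if } b_1(M)\ge 2.
\end{align*}
\end{cor}

In the preprint \cite{PO} the second formula carries an extra factor $|\Tor H_1(M)|$. It should be omitted: by the last section of \cite{PO}, connected sum with $L(p,q)$ multiplies both $\LE$ and $\chi$ by $p$. For non-admissible bundles over manifolds with $b_1\ge 1$, including the trivial bundle, we know of no earlier form of the theorem.

Correction terms of this kind have a long history. In the setting of Heegaard splittings they are due to Walker \cite{WA}, and Cappell, Lee and Miller \cite{CLM} expressed Walker's term through spectral flow and eta invariants. A gauge theoretic version is attributed to unpublished work of Mrowka and Walker, which we have not seen. Similar terms occur in the higher rank Casson invariants of Boden--Herald \cite{BH} and Bai--Zhang \cite{BZ}. The Seiberg--Witten analogue of Corollary \ref{Cor:QHS} is a theorem of Marcolli and Wang \cite{MW}.

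Our proof is by surgery, but it does not use the Floer exact triangle. We first show that $\Lambda$ can be computed with large perturbations. We then use Floer's perturbations along a knot \cite{BD} to bend the three sides of the surgery triangle in the pillowcase onto a tripod. The critical points on the three surgered manifolds then agree in pairs, and an excision lemma compares their signs and correction terms. This gives a surgery formula for $\Lambda$, and an induction reduces the theorem to Taubes' result. We end with an example in which the correction term for one bundle turns into an irreducible connection for another.

\section{Instanton Floer Homology and the corrected count}\label{inst}

Let $M$ be a closed oriented connected Riemannian $3$-manifold and $P$ a $U(2)$-bundle over it. We write $|H_1(M)|$ for the order of $H_1(M)$, and set it to zero if the group is infinite. The bundle $E=\ad(P)$ is oriented and Euclidean of rank three, and we identify it with $\mathfrak{so}(E)$ by the cross product. Let $\cB$ be the space of $L^2_1$ connections in $E$ modulo determinant one gauge transformations of $P$. It depends only on $E$, and every $SO(3)$-bundle over $M$ is of the form $\ad(P)$. A connection is \emph{irreducible}, \emph{abelian} or \emph{central} if its stabilizer modulo $\pm1$ is trivial, $SO(2)$ or $SO(3)$. In the last two cases it is \emph{reducible}.

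A \emph{reduction} is a pair $r=(A,u)$ with $u$ an $A$-parallel unit section of $E$. It splits $E$ as $\R u\oplus N$, where $N$ is a complex line bundle. Gauge classes of reductions correspond to line bundles $L$ with connection, by $P=L\oplus(L^{-1}\otimes\det P)$ and $N=L^2\otimes(\det P)^{-1}$. An abelian point of $\cB$ underlies two classes of reductions, and a central point underlies one. The bundle $P$ is admissible if and only if it has no flat reduction.

\subsection{Perturbations}
Normalize the Chern--Simons function so that $\nabla\CS=*F_A$. A cylinder function is a function
\[
A\longmapsto\int_{D^2}h(\hol_{1,z}A,\dots,\hol_{q,z}A)\,\mu(z).
\]
Here the holonomies are taken along the circles $S^1\times\{z\}$ of $q$ immersed solid tori which agree near a meridional disk, and are lifted to $SU(2)$. The function $h$ on $SU(2)^q$ is smooth and conjugation invariant, and $\mu\ge0$ is a compactly supported $2$-form of integral one. Let $\cP$ be the algebra of smooth functions of finitely many cylinder functions. We use the following standard facts, see \cite{CT} and \cite[Section 3]{KM}. The gradient of $f\in\cP$ is a smooth map from $L^2_1$ to $L^2$, and the norm
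\[
\|f\|=\sup_A\big(|f(A)|+\|\nabla f(A)\|_{L^\infty}+\|\Hess_A f\|_{L^2\to L^2}\big)
\]
is finite. The algebra $\cP$ separates gauge classes of smooth connections. Critical points of $\CS+f$ have smooth representatives. If $f_i\to f$, any sequence of critical points of $\CS+f_i$ has a subsequence converging in $\cB$ to a critical point of $\CS+f$.

At a critical point $A$ we have $(*d_A+\Hess_A f)\,d_A=0$, and we put
\[
H^0=\ker d_A\subset\Omega^0(E),\qquad H^1=\ker(*d_A+\Hess_A f)/\im d_A .
\]
The same notation is used on manifolds with boundary, with no boundary conditions. We call $f$ \emph{non-degenerate} if $H^1=0$ at all critical points, reducible or not. There are then finitely many of them. The next lemma is well known in similar settings \cite{H1,ME}. We recall the proof because we need some control over the perturbation. Call $f'$ \emph{normal} if it is a sum of cylinder functions whose functions $h$ vanish on commuting tuples. Such an $f'$ vanishes on all reducible connections, and so does its gradient, being invariant under the stabilizer.

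\begin{lemma}\label{Lem:gen}
Non-degenerate perturbations are open and dense in $\cP$. If the $\R u$-summand of $H^1$ vanishes at every critical reduction of $f$, then $f+f'$ is non-degenerate for some arbitrarily small normal $f'$.
\end{lemma}

\begin{proof}
Openness follows from compactness and the implicit function theorem. Let $A$ be critical, with stabilizer $\Gamma$, and put $H=H^1$. A $1$-form which is not $d_A$-exact changes the holonomy of based loops, to first order, by more than a conjugation. So there are finitely many loops whose holonomy in $SU(2)^q$ has stabilizer $\Gamma$, and for which $H$ embeds in the normal space to the conjugation orbit. Take thin solid tori around these loops and functions $h$ supported near that orbit. Invariant linear functions on the normal space give
\begin{itemize}
\item[(a)] perturbations whose differentials span the dual of $H^\Gamma$.
\end{itemize}
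The squared distance to the $\Gamma$-fixed subspace gives
\begin{itemize}
\item[(b)] a perturbation whose Hessian is positive definite on $(H^\Gamma)^\perp\subset H$.
\end{itemize}
They are normal in (a) if $A$ is irreducible, and in (b) if $A$ is abelian.

Now make four successively smaller changes. Use (b) at the finitely many central points, then (a) and Sard's theorem on the abelian stratum, then (b) at the finitely many abelian critical points, and finally (a) and Sard's theorem on the irreducible stratum. At each step the set to be treated is compact, since non-degenerate points are isolated. Under the hypothesis of the second statement the first two steps are not needed.
\end{proof}

The loops in this proof can be kept inside a submanifold $X\subset M$, provided that at all critical points encountered the restriction to $X$ is bijective on $H^0$ and injective on $H^1$.

\subsection{Signs and correction terms}
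For smooth $A$ consider the self-adjoint operator
\[
K_{A,f}=\begin{pmatrix}0&d_A^*\\ d_A&*d_A+\Hess_A f\end{pmatrix}\quad\text{on}\quad\Omega^0(E)\oplus\Omega^1(E).
\]
At a critical point its kernel is $H^0\oplus H^1$. If $K$ and $K'$ are self-adjoint operators with discrete spectrum and bounded difference, let $\SF^\pm(K,K')$ be the spectral flow from $K\pm\delta$ to $K'\pm\delta$ for small $\delta>0$, and put $\sig=\SF^++\SF^-$. For matrices, $\SF^-$ is the change in the number of positive eigenvalues, and $\sig$ is the change in signature. All three quantities are additive. They vanish along a path on which the kernel has constant dimension.

For a reduction, $K_{A,f}=K^\R_{A,f}\oplus K^N_{A,f}$. The second summand is complex linear, and when it is considered alone we count complex dimensions. For $f=0$ the first summand is the untwisted odd signature operator, which we denote by $K_\circ$. Define
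\begin{equation}\label{eq:sign}
\ep(A,f)=(-1)^{\SF^-(K_{B,0},\,K_{A,f})},
\end{equation}
where $B$ is any reducible connection. This does not depend on $B$, and is therefore gauge invariant; compare \cite[Section 5.6]{DO}. Indeed, given $B$ and $B'$, choose a $4$-manifold $W$ bounded by $M$ over which the line bundles of both splittings extend. We get an $SO(3)$-bundle over the double of $W$ which splits over each half. By additivity of the index, $\SF^-(K_{B,0},K_{B',0})$ is congruent mod $2$ to the difference between the indices of the twisted and untwisted anti-self-duality operators. This difference is $-2p_1-2(1-b_1+b_2^+)$, which is even. For a reduction $r=(A,u)$ we may take $B=A$, and we write
\begin{equation}\label{eq:signred}
\ep(r,f)=\ep(A,f)=(-1)^{\SF^-(K_\circ,\,K^\R_{A,f})}.
\end{equation}

Suppose that $c_1(N)$ is torsion, and choose a flat connection $\alpha$ in $N$. Let $K_\alpha$ be its odd signature operator and $\rho(\alpha)=\eta(K_\alpha)-\eta(K_\circ)$ its rho invariant \cite{APS}. Define
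\[
\rho(r,f)=\rho(\alpha)+\sig(K_\alpha,K^N_{A,f}).
\]
If $A$ induces the connection $\alpha+i\beta$ in $N$, the index theorem of \cite{APS} on $[0,1]\times M$ turns this into
\begin{equation}\label{eq:rho}
\rho(r,f)=\eta(K^N_{A,0})+\sig(K^N_{A,0},K^N_{A,f})-\eta(K_\circ)-c\int_M\beta\wedge d\beta,
\end{equation}
with $c$ a universal constant. The integral depends only on the curvature $d\beta$. Hence $\rho(r,f)$ is independent of $\alpha$ and gauge invariant. It does not change when $u$ is replaced by $-u$.

Let $\omega_1,\dots,\omega_b$ be closed forms representing a basis of $H^1(M;\Z)$. Call $f$ \emph{tame} with respect to this basis if $\sup|df_A(\omega_i u)|<2\pi$ for each $i$, the supremum being over all reductions $(A,u)$. Tame perturbations form a convex open neighborhood of zero, which is all of $\cP$ if $b_1(M)=0$. Since $d\,\CS_A(\omega_iu)=\pm2\pi\langle c_1(N)\cup[\omega_i],[M]\rangle$, every critical reduction of a tame $f$ has $c_1(N)$ torsion. For tame non-degenerate $f$ we can therefore define
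\begin{equation}\label{eq:Lambda}
\Lambda(M,P,f)=\sum_A\ep(A,f)+\frac14\sum_r\ep(r,f)\,\rho(r,f),
\end{equation}
summing over gauge classes of irreducible critical points and of critical reductions.

\subsection{Floer homology}
We give an irreducible critical point $A$ the parity $(-1)^{b_1(M)}\ep(A,f)$. This is the usual $\Z_2$-grading of the Floer complex, with the overall sign chosen to fit the formulas of \cite{PO}. If $P$ is admissible and $f$ is small, there are no critical reductions, and $\Lambda(M,P,f)=(-1)^{b_1(M)}\chi(I_*(M,P))$. So the theorem implies Corollary \ref{Cor:adm}.

If $b_1(M)=0$, the group $I_*(M,P,\sigma)$ of \cite{DM} is the homology of a complex generated by the irreducible critical points of a non-degenerate perturbation $f$ which vanishes on the reducible connections and near the central ones. Such an $f$ may be an infinite sum of cylinder functions, but a long partial sum gives the same value of \eqref{eq:Lambda}. The critical reductions are the flat ones, and they have $\ep=1$. The central ones have $\rho(r,f)=0$. At an abelian flat connection $\alpha$, the number $\sigma(\alpha)$ is the change in the real signature of the Hessian, that is, $2\sig(K^N_{\alpha,0},K^N_{\alpha,f})$. The values of $\rho(r,f)$ at the two reductions of $\alpha$ thus add up to $\rho(\ad\alpha)+\sigma(\alpha)$. So the theorem implies Corollary \ref{Cor:QHS}.

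\subsection{Topological ingredients}
For a null-homologous knot $\ell\subset M$, we write $M+n\cdot\ell$ for the result of $n$-surgery on $\ell$. Let $L_n$ be the result of $n$-surgery on the unknot in $S^3$. We need two kinds of surgery presentations.

\begin{lemma}[Ohtsuki \cite{OH}]\label{Lem:Oh}
The connected sum of any rational homology sphere with suitable lens spaces $\pm L_n$, $n\ge1$, is obtained by integral surgery on an algebraically split link in $S^3$.
\end{lemma}

\begin{lemma}[{Lescop \cite[Lemma 5.1.1]{LE}}]\label{Lem:Les}
Every $M$ is obtained from a rational homology sphere by $0$-surgery on $b_1(M)$ null-homologous knots with pairwise linking numbers zero.
\end{lemma}

We also use the following properties of $\LE$, see \cite[Sections 1.4 and 1.5]{LE}. It is the Casson invariant on integral homology spheres. On rational homology spheres it equals $\frac12|H_1|\lambda_W$ and changes sign with the orientation. Finally, Lescop's surgery formula gives
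\begin{equation}\label{eq:Les}
\LE(M+(n+1)\cdot\ell)-\LE(M+n\cdot\ell)-\LE(M)=\frac{1-n}{12}\,|H_1(M)|
\end{equation}
in the two cases that we need. In the first, $b_1(M)=0$ and $n\ge0$. In the second, $n=0$, the knot $\ell$ is one component of a link as in Lemma \ref{Lem:Les}, and $M$ is the result of $0$-surgery on the others; compare the calculations in \cite[Sections 5--7]{PO}.

\section{Independence of the perturbation}

We begin with a finite-dimensional statement. Let $(\Gamma,H)$ be one of the representations $(1,\R^a)$, $(SO(2),\R^a\oplus\C^k)$ and $(SO(3),\R^a\otimes\R^3)$. Let $\phi$ be an invariant function on a ball $B\subset H$ with finitely many critical orbits, all non-degenerate. Give a critical orbit $z$ the weight $w(z)=0$, $2$ or $1$ according as its stabilizer is trivial, a circle or $SO(3)$. In the last two cases choose a circle in the stabilizer. The Hessian is Hermitian on the complement of the fixed space of this circle, and we let $\varsigma(z)$ be its signature. Put
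\begin{align*}
S_1(\phi)&=\sum_{w(z)=0}(-1)^{\ind z}+\frac14\sum_{w(z)\ne0}(-1)^{\ind z}\,w(z)\,\varsigma(z),\\
S_2(\phi)&=\sum_z(-1)^{\ind z}\,w(z).
\end{align*}

\begin{lemma}\label{Lem:fin}
If two such functions agree outside a compact subset of the interior of $B$, they have the same $S_1$ and the same $S_2$.
\end{lemma}

\begin{proof}
After shrinking $B$ slightly, extend both functions in the same way to invariant Morse functions on the sphere $H\cup\{\infty\}$, see \cite{WS}. Regard them as functions on the closed $SO(3)$-manifold $Y=SO(3)\times_\Gamma(H\cup\{\infty\})$. It suffices to express $S_1$ and $S_2$ in terms of $Y$.

The circle $C=SO(2)$ acts freely away from its fixed set $Y^C$, which has constant complex codimension $d$. A critical orbit $z$ contains $w(z)$ points of $Y^C$, so $S_2=\chi(Y^C)$. By the equivariant handle decomposition, $\chi(Y/C,Y^C)$ is a sum over critical orbits. The term of $z$ is the compactly supported Euler characteristic of the quotient by $C$ of the free part of its negative bundle. A free orbit gives $2(-1)^{\ind z}$. For the other orbits, let $\nu$ be the number of negative eigenvalues of the Hermitian form. Note that the free part of $\R^a\oplus\C^\nu$ has quotient $\R^{a+1}\times\C P^{\nu-1}$. A fixed point therefore gives $-(-1)^{\ind z}\nu$, and has $\varsigma=d-2\nu$. An orbit $S^2$ gives $-(-1)^{\ind z}(2\nu+1)$, from its two poles and the open interval between them, and has $\varsigma=d-2\nu-1$. Adding up, $\chi(Y/C,Y^C)=2S_1-\frac d2\,S_2$.
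\end{proof}

\begin{prop}\label{Prop:inv}
The number $\Lambda(M,P,f)$ is the same for all metrics and all non-degenerate $f$ which are tame with respect to some basis of $H^1(M;\Z)$.
\end{prop}

\begin{proof}
The critical points do not depend on the metric. Neither do $\rho(\alpha)$ and the dimensions of the kernels of $K_\circ$, $K_\alpha$ and the summands of $K_{A,f}$. Since $K^N_{B,0}$ contributes only even numbers to \eqref{eq:sign}, each term of \eqref{eq:Lambda} is independent of the metric. Any two bases have small tame perturbations in common, so we may fix the basis. By convexity and Lemma \ref{Lem:gen}, it remains to show that every tame $f_*$ has a neighborhood on whose non-degenerate elements $\Lambda$ is constant.

Let $A_*$ be a critical point of $\CS+f_*$, with stabilizer $\Gamma$ and $H=H^1$. Then $(\Gamma,H)$ is one of the representations above. For $f$ near $f_*$, solve the critical point equation in the slice $A_*+\ker d^*_{A_*}$ in the directions orthogonal to $H$. This gives the Kuranishi model, an equivariant embedding $j_f$ of a closed ball $B\subset H$ into the slice, depending continuously on $f$. The critical points of $\CS+f$ in a fixed neighborhood of $[A_*]$ correspond to the critical orbits of $\phi_f=(\CS+f)\circ j_f$ in the interior of $B$.

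Let $A=j_f(z)$ be a non-degenerate critical point. Then $K_{A,f}$ is the sum of a block on $\Omega^0\oplus\im d_A$, whose spectrum is symmetric, and of the Hessian of $\CS+f$ on $\ker d_A^*$. Consider the small eigenvalues, which come from $\ker K_{A_*,f_*}=\operatorname{Lie}\Gamma\oplus H$. The first block has $\dim\Gamma_z$ zero eigenvalues and $\dim\Gamma/\Gamma_z$ small pairs $\pm\lambda$. The small eigenvalues of the second block have the signs of the Hessian of $\phi_f$ normal to the orbit, because that Hessian is what remains after the non-degenerate directions are eliminated. All of this is $\Gamma_z$-equivariant. So $\dim H-\ind z$ small eigenvalues are positive, and
\[
\ep(A,f)=\ep(A_*,f_*)\,(-1)^{\dim H+\ind z},\qquad \rho(r,f)=\rho_*+\varsigma(z)
\]
for any reduction $r$ of $A$. Here $\rho_*$ is the common value of $\rho(\,\cdot\,,f_*)$ on the reductions of $A_*$. The contribution of the chart to $\Lambda$ is thus
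\begin{equation}\label{eq:chart}
\ep(A_*,f_*)\,(-1)^{\dim H}\,\big(S_1(\phi_f)+\tfrac14\,\rho_*\,S_2(\phi_f)\big).
\end{equation}
In particular, $\Lambda$ is locally constant on the set of non-degenerate perturbations.

Let $\mathcal Z\subset\cB$ be the compact critical set of $\CS+f_*$. For each chart, remove $j_{f_*}(\operatorname{int}\frac12B)$ from $\mathcal Z\cup j_{f_*}(B)$. What remains is a compact subset $\mathcal C$ of $\cB$ which misses $[A_*]$. Since $\cP$ separates points, there are finitely many charts and functions $\psi_1,\dots,\psi_k\in\cP$ such that $\sum\psi_i=1$ near $\mathcal Z$ and $\psi_i=0$ near the set $\mathcal C_i$ of the $i$-th chart. Given non-degenerate $f$ and $\tilde f$ close to $f_*$, put
\[
f_i=f+(\psi_1+\dots+\psi_i)(\tilde f-f),\qquad 0\le i\le k.
\]
These are close to $f_*$, so their critical points are close to $\mathcal Z$, where $f_k=\tilde f$. By adding the same small perturbation to $f$ and $\tilde f$, we may assume that all the $f_i$ are non-degenerate. The functions $f_{i-1}$ and $f_i$ agree near $\mathcal C_i$. Hence they have the same critical points, with the same contributions, outside the $i$-th chart. In that chart $\phi_{f_{i-1}}=\phi_{f_i}$ outside $\frac12B$. By \eqref{eq:chart} and Lemma \ref{Lem:fin}, $f_{i-1}$ and $f_i$ give the same value of $\Lambda$. Therefore so do $f$ and $\tilde f$.
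\end{proof}

We now write $\Lambda(M,P)$, or $\Lambda(M)$ when the bundle is understood.

\section{The surgery formula}

This section proves the counterpart of \eqref{eq:Les} for $\Lambda$.

\begin{prop}\label{Prop:surg}
Let $\ell$ be a null-homologous knot in $M$, and let $n\ge0$. Given a bundle over one of the manifolds $M$, $M+n\cdot\ell$ and $M+(n+1)\cdot\ell$, there are bundles over the other two, with the same adjoint bundle over the exterior of $\ell$, such that
\[
\Lambda(M+(n+1)\cdot\ell)-\Lambda(M+n\cdot\ell)-\Lambda(M)=\kappa\cdot|H_1(M)|.
\]
If $n\ge1$ then $\kappa=(1-n)/6$. If $n=0$ then $\kappa=0$ when the bundle over $M+0\cdot\ell$ is admissible, and $\kappa=1/2$ when it is not.
\end{prop}

\subsection{Excision}
Let $T$ be a flat torus and $a$ a flat connection in a Euclidean or Hermitian bundle over it. A \emph{piece} is a compact oriented Riemannian $3$-manifold with boundary $\pm T$, with a bundle, a connection $A$, and a bounded symmetric operator $\cH$ on $1$-forms. We require that the metric be a product and $A=a$ on a collar, and that $\cH$ be supported away from the collar. In our applications $\cH$ is the Hessian of a perturbation, or a summand of it. A piece is \emph{critical} if $(*d_A+\cH)\,d_A=0$, and its groups $H^0$ and $H^1$ are then defined. Two critical pieces \emph{match} if these groups have the same images in $H^0(T;a)$ and $H^1(T;a)$.

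Let $X,X'$ be pieces with boundary $T$, and $V,V'$ pieces with boundary $-T$. Form the closed manifolds
\[
Z=(X\cup V)\sqcup(X'\cup V'),\qquad Z'=(X\cup V')\sqcup(X'\cup V),
\]
with their operators $K_Z$ and $K_{Z'}$. We compare these by a rotation, as in the work of Bunke \cite{BU} and Br\"uning--Lesch \cite{BL} on the eta invariant. View the two necks of $Z$ as a single copy of $[-1,1]\times T$, with the bundle tensored by $\R^2$. Let $J$ be the rotation of $\R^2$ by a right angle. Let $\theta$ be a function on $[-1,1]$ equal to $0$ near the end at $X\sqcup X'$ and to $1$ near the other end. Adding $t\,d\theta\otimes J$ to the connection on the neck gives an operator $K(t)=K_Z+tG$, with $G$ of order zero. Multiplication by $\exp(\frac\pi2\theta J)$ on the neck, extended by $1$ over $X,X'$ and by $\pm1$ over $V,V'$, is a unitary map which conjugates $K(\pi/2)$ to $K_{Z'}$. We identify these two operators.

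\begin{lemma}\label{Lem:exc}
\textup{(a)} Suppose that all four pieces are critical, and that $X$ matches $X'$ or $V$ matches $V'$. Then $\SF^\pm(K_Z,K_{Z'})=0$.

\textup{(b)} If $\cH=0$ on all four pieces, critical or not, then $\eta(K_{Z'})-\eta(K_Z)=\sig(K_Z,K_{Z'})$.
\end{lemma}

\begin{proof}
(a) The modified connection on the neck is flat, so $\ker K(t)=H^0_t\oplus H^1_t$ for the corresponding cohomology groups. There is a Mayer--Vietoris sequence
\[
0\to H^0_t\to W^0\xrightarrow{\ \Phi^0_t\ }H^0(T;a)\otimes\R^2\to H^1_t\to W^1\xrightarrow{\ \Phi^1_t\ }H^1(T;a)\otimes\R^2,
\]
where $W^i=H^i(X\sqcup X')\oplus H^i(V\sqcup V')$ and $\Phi^i_t(\zeta,\zeta')=e^{tJ}\zeta|_T-\zeta'|_T$. It shows that the $W^i$ are finite-dimensional. By the matching hypothesis, one of the two summands of $W^i$ has $J$-invariant image. The rank of $\Phi^i_t$ is therefore independent of $t$, and so is $\dim\ker K(t)$.

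(b) As $\tau\to0$, the heat kernel of $K(t)^2$ on the support of $G$ agrees to all orders with the one on the infinite cylinder. There $K(t)$ is conjugate by $e^{t\theta J}$ to an operator of the form $K\otimes1$, while $G$ has the form $G'\otimes J$. Since $J$ has trace zero, $\operatorname{Tr}(Ge^{-\tau K(t)^2})$ tends to zero with $\tau$. For $t$ in a short interval, choose $\lambda>0$ with $\pm\lambda$ outside the spectrum. Let $\Pi$ be the spectral projection onto $|K(t)|>\lambda$, and let $\eta_t(s)$ be the eta function of this part of the spectrum. Then
\[
\frac{\partial}{\partial t}\,\eta_t(s)=-\frac{s}{\Gamma(\frac{s+1}2)}\int_0^\infty\tau^{(s-1)/2}\operatorname{Tr}\big(G\,\Pi\,e^{-\tau K(t)^2}\big)\,d\tau .
\]
The integral converges for $\operatorname{Re}s>-1$, so the right hand side vanishes at $s=0$. Thus $\eta(K(t))$ changes only through the signs of its small eigenvalues.
\end{proof}

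\subsection{Solid tori}
Fix a unit vector $u\in\R^3$. For $p\in H^1(T;\R)$, viewed as a constant form, let $a_p=d+2\pi p\,u$. Every flat connection in the trivial bundle $T\times\R^3$ is equivalent to some $a_p$, where $p$ is unique up to sign and translation by $2H^1(T;\Z)$. The quotient is the pillowcase; for its use in counting flat connections see \cite{BD,H2}. A reduction determines $p$ up to translation only. We call $p$ the \emph{boundary value} of a connection, or of a reduction, on a manifold with boundary $\pm T$.

Let $V=S^1\times D^2$, with meridian $m'=\partial D^2$, longitude $l'=S^1$, and the trivial bundle. Let $g$ be a smooth odd function of period $2$. Let $w_\xi\in SU(2)$ be the holonomy along $l'$ of $a_p$ when $p(l')=\xi$. Choose a class function $h$ with $\frac{d}{d\xi}h(w_\xi)=-4\pi^2g(\xi)$, and let $f_g$ be the cylinder function defined by $V$ and $h$. At a reduction with longitudinal holonomy $w_\xi$, the $\R u$-summand $\cH^\R$ of its Hessian is given by
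\begin{equation}\label{eq:Hess}
\langle\cH^\R\beta,\beta\rangle=-g'(\xi)\int_{D^2}\Big(\int_{S^1\times\{z\}}\beta\Big)^2\mu(z).
\end{equation}
The first part of the next lemma is due to Floer, see \cite{BD}.

\begin{lemma}\label{Lem:torus}
Up to gauge, the equation $*F_A+\nabla f_g=0$ on $V$ has exactly one solution for each $\xi\in[0,1]$. It is reducible, its curvature is $2\pi g(\xi)\,\mu\,u$, and its boundary value is $(p(m'),p(l'))=(g(\xi),\xi)$. It has the same stabilizer as $a_p$, and $H^0(V)=H^0(T;a_p)$. The map $H^1(V)\to H^1(T;a_p)=H^1(T;\R)\otimes H^0(T;a_p)$ is injective, with image $(g'(\xi),1)\otimes H^0(T;a_p)$.
\end{lemma}

\begin{proof}
The equation reads $F_A=\Theta(\hol A)\,\mu$, where $\Theta$ is the equivariant map with $\Theta(w_\xi)=2\pi g(\xi)u$. Pull $A$ back to $\R\times D^2$. Trivialize the bundle by parallel transport along the rays of $\{0\}\times D^2$ and then along $\R$. The curvature has no component along $\R$, so $A$ is pulled back from the disk, and it has no radial component. The deck transformation preserves $A$ and is therefore a constant $w\in SU(2)$. The equation now gives $A=d+\Theta(w)\beta$, where $\beta$ is the primitive of $\mu$ with no radial component. Conversely, every $w$ gives a solution. Its meridional holonomy is the exponential of $\pm\Theta(w)$, an equivariant function of $w$.

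The same trivialization can be applied to a first order deformation of $A$. It shows that solutions of the linearized equation correspond, modulo $\im d_A$, to variations of $w$ modulo conjugation. Hence $H^0(V)$ and $H^1(V)$ are the kernel and cokernel of $\operatorname{Ad}w-1$. The last claim follows by differentiating the two boundary holonomies.
\end{proof}

We can now compute $\Lambda$ for the surgeries on the unknot. If $Q\subset SU(2)$ is finite and $S^3$ is oriented as the boundary of the ball in $\C^2$, then by \cite[II, Proposition 2.12]{APS} a character $\alpha$ of $Q=\pi_1(S^3/Q)$ has
\begin{equation}\label{eq:APS}
\rho(\alpha)=\frac1{|Q|}\sum_{\gamma\ne1}(\alpha(\gamma)-1)\cot^2(\theta_\gamma/2),
\end{equation}
where $e^{\pm i\theta_\gamma}$ are the eigenvalues of $\gamma$.

\begin{lemma}\label{Lem:lens}
For $n\ge1$ and any bundle, $\Lambda(L_n)=-(n-1)(n-2)/12=2\LE(L_n)$. For $L_0=S^1\times S^2$, we have $\Lambda=0$ if the bundle is admissible and $\Lambda=-1/2$ if it is not.
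\end{lemma}

\begin{proof}
For $n\ge1$, the manifold $L_n$ is the quotient of $S^3$ by the cyclic subgroup of order $n$ in $SU(2)$. The perturbation $f=0$ is non-degenerate, and there are no irreducible flat connections. The $n$ flat reductions have $\ep=1$, and their bundles $N$ have holonomy $\alpha_0\alpha^2$, where $\alpha_0$ is fixed and $\alpha$ runs over all characters. The sum $\sum_\alpha\alpha^2(\gamma)$ vanishes unless $\gamma=\pm1$, and the cotangent in \eqref{eq:APS} vanishes for $\gamma=-1$. Hence
\[
4\Lambda(L_n)=-\sum_{k=1}^{n-1}\cot^2(\pi k/n)=-\frac{(n-1)(n-2)}3 .
\]
The value of $\LE(L_n)$ follows from \eqref{eq:Les}.

An admissible bundle over $S^1\times S^2$ has no flat connections. Otherwise $E$ is trivial, and we use $f_g$ on a neighborhood of $S^1\times\{\text{point}\}$, with $g$ a small multiple of $\sin\pi\xi$. The meridian bounds a disk outside this neighborhood, so $g(\xi)=0$ at a critical point. The critical points are therefore the two central connections. By \eqref{eq:Hess}, the Hessian on $H^1(S^1\times S^2;\R)$ is negative at one and positive at the other. They have $(\ep,\rho)=(1,-1)$ and $(-1,1)$, so $\Lambda=-1/2$.
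\end{proof}

\subsection{The tripod}
Let $X$ be the exterior of $\ell$, let $T=\partial X$, and let $m,l$ be the meridian and the Seifert longitude. Use the coordinates $x=p(m)$ and $y=p(l)$ on $H^1(T;\R)$. Since $H_1(X)=H_1(M)\oplus\Z m$, the restriction $H^1(X;\R)\to H^1(T;\R)$ has kernel $H^1(M;\R)$, and its image is the horizontal line $y=0$. Consider the triangle with vertices
\[
v_0=(0,0),\qquad v_1=(0,1),\qquad v_2=(1,-n).
\]
It is a lattice triangle of area $1/2$, so it embeds in the pillowcase. Its sides $v_0v_1$, $v_0v_2$ and $v_1v_2$ lie on the lines $p(m)=0$, $p(nm+l)=0$ and $p((n+1)m+l)=1$. Accordingly we write
\[
M_{01}=M,\qquad M_{02}=M+n\cdot\ell,\qquad M_{12}=M+(n+1)\cdot\ell,
\]
and $M_{ij}=X\cup V_{ij}$. Put $c_{12}=1$ and $c_{01}=c_{02}=-1$. Pairs of indices are unordered, and $\{i,j,k\}=\{0,1,2\}$. We have to compute $\sum c_{ij}\Lambda(M_{ij})$.

Identify $V_{ij}$ with $S^1\times D^2$, preserving orientation, so that $l'$ is one of the other two filling slopes. Let $v$ be the vertex where the sides belonging to $m'$ and $l'$ meet. Given a bundle over $X$ trivialized over $T$, glue it to the trivial bundle over $V_{ij}$ by the map $T\to SO(2)$ which carries $a_0$ to $a_v$. This translates the boundary values in Lemma \ref{Lem:torus} by $v$. We obtain bundles over all three manifolds. Any one of them can be prescribed, by the choice of the bundle over $X$ and its trivialization.

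Choose a point $o$ and a closed disk $\Delta$ around it, both inside the open triangle and away from the lines $y\in\Z$. Call the segment $v_io$ the $i$-th \emph{leg}. No leg is horizontal. Round off the corner of the broken line $v_i\,o\,v_j$ inside $\Delta$. In the coordinates of $V_{ij}$ the triangle has vertices $(0,0)$, $(0,\pm1)$, $(\pm1,0)$. So the rounded line is a graph over the side $v_iv_j$, and it extends to the graph of a smooth odd function $g_{ij}$ of period $2$ with $|g_{ij}|<1$.

Choose disjoint solid tori in $X$ whose cores $\gamma_1,\dots,\gamma_b$ form a basis of $H_1(M)/\Tor$. Let $f_X$ be the sum of the functions $f_g$ on these solid tori, with $g=\frac12\sin\pi\xi$, and of a normal perturbation $f'$ supported in the interior of $X$. On $M_{ij}$ we use the perturbation
\[
f_{ij}=f_X+f_{g_{ij}},
\]
and we write $\ep_{ij}$ and $\rho_{ij}$ for the resulting signs and correction terms. By a \emph{solution on $X$} we mean a solution of $*F_A+\nabla f_X=0$. By Lemma \ref{Lem:torus}, the critical points of $\CS+f_{ij}$ correspond bijectively to the gauge classes of solutions on $X$ with boundary value on the rounded line $v_i\,o\,v_j$. By the same lemma and Mayer--Vietoris, restriction to $X$ is bijective on $H^0$ and injective on $H^1$.

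Let $p$ be a point of the $i$-th leg outside $\Delta$. The solutions on $V_{ij}$ and $V_{ik}$ with boundary value $p$ match, because their two curves coincide near $p$. So do their $\R u$-summands and their $N$-summands. Let $\cH^\R_{ij}$ be the operator \eqref{eq:Hess} of the solution on $V_{ij}$, and put
\[
\ep^\R_{ij}(p)=(-1)^{\SF^-(K_\circ,\,K_\circ+\cH^\R_{ij})}\quad\text{on } M_{ij}.
\]

\begin{lemma}\label{Lem:real}
The sign $\ep^\R_{ij}(p)$ does not depend on $(M,\ell)$, and $c_{ij}\ep^\R_{ij}(p)+c_{ik}\ep^\R_{ik}(p)=0$.
\end{lemma}

\begin{proof}
Consider $K_\circ+s\cH^\R_{ij}$ for $0\le s\le1$. By Lemma \ref{Lem:torus} for the function $sg_{ij}$, its kernel consists of the constants and of the classes in $H^1(X;\R)$ which restrict into the line spanned by $(sg_{ij}',1)$, in the coordinates of $V_{ij}$. As $s$ grows, this line turns from the direction of the side $v_iv_j$ to that of the leg, inside the angle of the triangle at $v_i$. The subspace $\R\oplus H^1(M;\R)$ of the kernel is independent of $s$. There is one more dimension exactly when the line is horizontal. The extra class has non-zero period on $l'$, so by \eqref{eq:Hess} its eigenvalue crosses zero transversely. It moves up if $g'_{ij}<0$, that is, if the line turns counterclockwise. (The bases $m',l'$ and $m,l$ have the same orientation.) This proves the first claim.

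The paths for $M_{ij}$ and $M_{ik}$ together sweep out the angle at $v_i$. If $n\ge1$, the closed angles at $v_1$ and $v_2$ contain no horizontal direction, and the angle at $v_0$ contains one in its interior. If $n=0$, the only horizontal direction is that of the side $v_0v_2$, at $s=0$. It contributes to $\SF^-$ if and only if the eigenvalue moves up. The line turns counterclockwise at $v_0$ and clockwise at $v_2$. In all cases, the two signs are opposite for $i=0$ and equal for $i=1,2$.
\end{proof}

\begin{lemma}\label{Lem:signs}
If $A$ is a solution on $X$ with boundary value $p$ on the $i$-th leg outside $\Delta$, then $c_{ij}\ep_{ij}(A)+c_{ik}\ep_{ik}(A)=0$.
\end{lemma}

\begin{proof}
Assume that $A=a_p$ on a collar. The section $u$ extends from the collar to a unit section over $X$, because $E$ has a unit section over $M_{ij}$ and any two are homotopic over $V_{ij}$. Choose a connection $B$ on $X$, equal to $a_p$ on the collar, for which this extension is parallel. Let $s_{ij}$ be the value of $\SF^-$ on $M_{ij}$ when the data on $X$ change from $(B,0)$ to $(A,f_X)$ and those on $V_{ij}$ are kept fixed. By \eqref{eq:sign} and \eqref{eq:signred}, $\ep_{ij}(A)=(-1)^{s_{ij}}\ep^\R_{ij}(p)$. In view of Lemma \ref{Lem:real}, we need $s_{ij}\equiv s_{ik}$ mod $2$.

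Take $V=V_{ij}$ and $V'=V_{ik}$. Let $X'$ be $V_{ij}$ with the orientation and the sign of the perturbation reversed. With $(A,f_X)$ on $X$, we have $\SF^-(K_Z,K_{Z'})=0$ by Lemma \ref{Lem:exc}(a). With $(B,0)$ on $X$, the whole family $K(t)$ splits. The $\R u$-summands of the pieces are critical even though $B$ need not be flat, so they contribute zero by the same lemma. The $N$-summands contribute an even number. By additivity, $s_{ij}-s_{ik}$ is even.
\end{proof}

We turn to the reductions. The flat reductions on $X$, if there are any, form a torsor over $\Hom(H_1(X),U(1))$. Since $N$ has trivial holonomy along $l$, their boundary values fill one circle $y=e$ in $\R^2/2\Z^2$, with $e\in\{0,1\}$. Let $\mathcal S_i$ be the finite set of points of this circle which lie on the $i$-th leg or on its negative. If there are no flat reductions, let $\mathcal S_i$ be empty. Replacing $u$ by $-u$ changes $p$ to $-p$ and changes neither $\ep$ nor $\rho$. We set $\ep^\R_{ij}(-p)=\ep^\R_{ij}(p)$.

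\begin{lemma}\label{Lem:red}
The perturbation $f_{ij}$ is tame. Its critical reductions are flat on $X$, have boundary values in $\mathcal S_i\cup\mathcal S_j$, and the $\R u$-summand of their $H^1$ vanishes. For each $p\in\mathcal S_i$, the signs of the critical reductions with boundary value $p$ add up to $|H_1(M)|\cdot\ep^\R_{ij}(p)$.
\end{lemma}

\begin{proof}
The term $f'$ plays no role here. The core of $V_{ij}$ is rationally null-homologous unless $M_{ij}=M+0\cdot\ell$. Take the basis of $H^1(M_{ij};\Z)$ dual to $\gamma_1,\dots,\gamma_b$ and, in that case, the core. Since $|g_{ij}|<1$ and $|\frac12\sin\pi\xi|<1$, the perturbation is tame.

The curvature of a critical reduction is $2\pi\big(g_{ij}(\xi)\,\mu+\frac12\sum_\nu\sin(\pi\xi_\nu)\,\mu_\nu\big)u$, where $\mu$ and $\mu_\nu$ are Poincar\'e dual to the core and to $\gamma_\nu$. It is exact by tameness, and the $\gamma_\nu$ are linearly independent modulo the core. Hence all $\xi_\nu$ are integers, and the reduction is flat on $X$. The same argument applies to the $\R u$-summand of the linearized equation. It shows that a solution is closed on $X$ and has zero periods on the $\gamma_\nu$. Its class on $T$ is both horizontal and parallel to a leg, hence zero. So the solution is exact.

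This remains true if the Hessians along the $\gamma_\nu$ are multiplied by $t\in(0,1]$. At $t=0$ the kernel gains the summand $H^1(M;\R)$, on which the derivative in $t$ is the form $-\frac\pi2\sum_\nu\cos(\pi\xi_\nu)(\int_{\gamma_\nu}\beta)^2$. Therefore
\[
\ep_{ij}(r)=\ep^\R_{ij}(p)\cdot\prod_{\nu=1}^b\cos\pi\xi_\nu .
\]
Conversely, every flat reduction on $X$ with boundary value $p$ and integral $\xi_\nu$ extends to a critical one. The flat reductions with boundary value $p$ form a torsor over $\Hom(H_1(M),U(1))$. So each of the $2^b$ choices of the signs $\cos\pi\xi_\nu$ occurs $|\Tor H_1(M)|$ times, and the last claim follows.
\end{proof}

From now on, let $X'$ be the exterior of the unknot in $S^3$, with its meridian and longitude identified with $m$ and $l$. Give it the bundle whose flat reductions have boundary values on the same circle $y=e$. There is one such reduction $r'_p$ for each point $p$ of the circle. We fill $X'$ with the same three solid tori, using the same functions $g_{ij}$ and no perturbation on $X'$.

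\begin{lemma}\label{Lem:rho}
If $r$ is a critical reduction with boundary value $p\in\mathcal S_i$, then
\[
\rho_{ij}(r)-\rho_{ik}(r)=\rho_{ij}(r'_p)-\rho_{ik}(r'_p).
\]
\end{lemma}

\begin{proof}
We may assume that $p$ lies on the leg. Form $Z$ and $Z'$ from $X$, $X'$, $V_{ij}$ and $V_{ik}$. We must show that \eqref{eq:rho}, summed over the two components, has the same value on $Z$ and $Z'$.

Let $K_Z,K_{Z'}$ be the operators of the $N$-summands, and let $K^0_Z,K^0_{Z'}$ be the same operators without the Hessians. By Lemma \ref{Lem:exc}(b) and additivity,
\[
\big(\eta(K^0_{Z'})+\sig(K^0_{Z'},K_{Z'})\big)-\big(\eta(K^0_Z)+\sig(K^0_Z,K_Z)\big)=\sig(K_Z,K_{Z'}).
\]
This vanishes by Lemma \ref{Lem:exc}(a), since $V_{ij}$ matches $V_{ik}$.

Next give all four pieces the trivial real line bundle and $\cH=0$. Now $X$ matches $X'$, since for both the image of $H^1$ is the horizontal line. By the two parts of Lemma \ref{Lem:exc}, $\eta(K_\circ)$ is the same on $Z$ and $Z'$.

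Finally, $d\beta=2\pi g_{ij}(\xi)\mu$ on both $X\cup V_{ij}$ and $X'\cup V_{ij}$. For the $0$-filling this form is zero, since it is exact. Otherwise $\int\beta\wedge d\beta$ is $(2\pi g_{ij}(\xi))^2$ times the rational linking number of the core with $l'$. This number is determined by the classes of $m'$, $l'$ and $l$ in $H_1(T)$, so it is the same for $X$ and $X'$. The same holds for $V_{ik}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop:surg}]
We first choose $o$, $\Delta$ and $f'$ so that all three $f_{ij}$ are non-degenerate and no solution on $X$ has its boundary value in $\Delta$. Start with any $o$ and $\Delta$. By Lemmas \ref{Lem:gen} and \ref{Lem:red}, we can choose $f'$ so that $f_{01}$ is non-degenerate. Then only finitely many points of the graph of $g_{01}$ are boundary values of solutions on $X$. Take as the new $o$ a point of this graph which is not one of them and has $y\notin\Z$. Every point of the open triangle lies on the graph of some multiple $sg_{01}$. So compactness for the perturbations $f_X+f_{sg_{01}}$ on $M_{01}$ shows that a small disk $\Delta$ around $o$ contains no boundary values, and that this persists under small changes of $f'$. Define new functions $g_{ij}$ from this $o$ and $\Delta$. Three more applications of Lemmas \ref{Lem:gen} and \ref{Lem:red} make all the $f_{ij}$ non-degenerate. By Proposition \ref{Prop:inv}, they compute $\Lambda(M_{ij})$.

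Each solution on $X$ with boundary value on the tripod now occurs in exactly two of the three counts. By Lemma \ref{Lem:signs}, the irreducible ones cancel in $\sum c_{ij}\Lambda(M_{ij})$, and a reduction $r$ over $\mathcal S_i$ contributes $\frac14c_{ij}\ep_{ij}(r)(\rho_{ij}(r)-\rho_{ik}(r))$. By Lemmas \ref{Lem:red} and \ref{Lem:rho},
\begin{equation}\label{eq:sum}
\sum c_{ij}\Lambda(M_{ij})=|H_1(M)|\cdot\frac14\sum_{i=0}^2\ \sum_{p\in\mathcal S_i}c_{ij}\,\ep^\R_{ij}(p)\,\big(\rho_{ij}(r'_p)-\rho_{ik}(r'_p)\big),
\end{equation}
where for each $i$ on the right we fix an order of the other two indices. This finishes the proof if $b_1(M)>0$.

Let $b_1(M)=0$, so that $X$ has flat reductions. Formula \eqref{eq:sum} also applies to the unknot, with the same tripod. Indeed, the flat connections on $X'$ are reducible and their boundary values miss $\Delta$. The critical points on its fillings are non-degenerate by Lemma \ref{Lem:red}, because $H^1(X';N)=0$ unless the connection is central, in which case $K^N=K^\R\otimes\C$. By Lemma \ref{Lem:real}, the factor multiplying $|H_1(M)|$ in \eqref{eq:sum} is therefore $\Lambda(L_{n+1})-\Lambda(L_n)-\Lambda(S^3)$. For $n=0$, the bundles over $M+0\cdot\ell$ and $L_0$ are both admissible if $e=1$ and both non-admissible if $e=0$. By Lemma \ref{Lem:lens}, the factor equals $\kappa$.
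\end{proof}

\section{Case of $b_1(M)=0$}

For a rational homology sphere put $R(M,P)=\Lambda(M,P)-2\LE(M)$. By Proposition \ref{Prop:surg} and \eqref{eq:Les}, for $n\ge1$ and with bundles as in that proposition,
\begin{equation}\label{eq:R}
R(M+(n+1)\cdot\ell)=R(M+n\cdot\ell)+R(M).
\end{equation}
We also have $R(-M,P)=-R(M,P)$. To see this, reverse the orientation and the sign of $f$. This replaces each $K_{A,f}$ by an operator conjugate to $-K_{A,f}$. It changes the sign of $\rho(r,f)$, and it multiplies $\ep(A,f)$ by $(-1)^{\dim\ker K_{B,0}+\dim\ker K_{A,f}}$. As $b_1(M)=0$, the first kernel has odd dimension. At a non-degenerate critical point, the second has odd dimension exactly when $A$ is reducible. So each term of \eqref{eq:Lambda} changes sign.

\begin{prop}\label{Prop:b0}
If $M$ is a rational homology sphere, then $\Lambda(M,P)=2\LE(M)$ for every bundle $P$.
\end{prop}

\begin{proof}
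The induction follows the one used by Scaduto \cite{SC} for the Euler characteristic of framed instanton homology.

Let $M$ be an integral homology sphere and let $f$ be small. The only critical reduction is the trivial connection, and it has $\rho(r,f)=0$. By Taubes' theorem \cite{CT}, $\Lambda(M)=\pm2\LE(M)$, with a universal sign which depends only on conventions. To find the sign, let $\ell$ be the right-handed trefoil. Then $S^3+5\cdot\ell$ is one of the lens spaces $\pm L_5$ \cite{MO}, so $R$ vanishes on it by Lemma \ref{Lem:lens}. Since $R(S^3)=0$, formula \eqref{eq:R} gives $R(S^3+1\cdot\ell)=0$. The Casson invariant of $S^3+1\cdot\ell$ is non-zero, so the sign is plus.

Next let $M$ be obtained by surgery on an algebraically split link in $S^3$, with non-zero integer coefficients $n_1,\dots,n_k$. We show that $R$ vanishes for all bundles, by induction on $\sum|n_i|$. If all $|n_i|=1$, then $M$ is an integral homology sphere. Otherwise, after reordering and possibly reversing orientation, $n_k=n+1\ge2$. Let $\Sigma$ be the result of surgery on the other components. The last component $\ell$ is null-homologous in $\Sigma$, and $M=\Sigma+(n+1)\cdot\ell$. The induction hypothesis applies to $\Sigma$ and $\Sigma+n\cdot\ell$, so $R(M,P)=0$ by \eqref{eq:R}.

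Finally, let $\Sigma$ be any rational homology sphere, with a bundle $P$. Choose a bundle over $\Sigma\,\#\,L_n$ which agrees with $P$ outside a ball in $\Sigma$. Apply \eqref{eq:R} repeatedly to an unknot in that ball. A bundle over $\Sigma$ is determined by its restriction to the complement of a ball, so $R(\Sigma\,\#\,L_n)=n\cdot R(\Sigma,P)$. Thus if $R$ vanishes for all bundles over $\Sigma\,\#\,L_n$, it vanishes for all bundles over $\Sigma$. The same holds for $-L_n$, by reversing orientation. Lemma \ref{Lem:Oh} completes the proof.
\end{proof}

\section{Case of $b_1(M)=1$}

\begin{prop}\label{Prop:b1}
If $b_1(M)=1$, then $\Lambda(M,P)-2\LE(M)$ equals $\frac16|\Tor H_1(M)|$ when $P$ is admissible, and $-\frac13|\Tor H_1(M)|$ when it is not.
\end{prop}

\begin{proof}
By Lemma \ref{Lem:Les}, $M=\Sigma+0\cdot\ell$ for a null-homologous knot in a rational homology sphere, and then $|H_1(\Sigma)|=|\Tor H_1(M)|$. Propositions \ref{Prop:surg} and \ref{Prop:b0}, followed by \eqref{eq:Les}, give
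\begin{align*}
\Lambda(M,P)&=2\LE(\Sigma+1\cdot\ell)-2\LE(\Sigma)-\kappa\,|H_1(\Sigma)|\\
&=2\LE(M)+\big(\tfrac16-\kappa\big)\,|H_1(\Sigma)|,
\end{align*}
where $\kappa=0$ if $P$ is admissible and $\kappa=1/2$ otherwise.
\end{proof}

\begin{remark}
The coefficients $-1/12$ and $1/6$ in the main theorem are the negatives of the zeta regularized sums $1+3+5+\cdots$ and $2+4+6+\cdots$. These sums run over the positive degrees which $N$ can have on a generator of $H_2(M)$. Reductions of non-zero degree are never flat, and $\Lambda$ does not see them. This is only an observation; compare the discussion of the case $b_1=1$ in Mari\~no--Moore \cite{MM}.
\end{remark}

\section{Case of $b_1(M)\ge2$}

\begin{prop}\label{Prop:b2}
If $b_1(M)\ge2$, then $\Lambda(M,P)=2\LE(M)$ for every bundle $P$.
\end{prop}

\begin{proof}
We use induction on $b_1(M)$. Take a presentation as in Lemma \ref{Lem:Les}, let $\ell$ be one of its components, and write $M=Y+0\cdot\ell$. Put $Y'=Y+1\cdot\ell$. Then $H_1(Y')\cong H_1(Y)$ has rank $b_1(M)-1\ge1$. By Proposition \ref{Prop:surg} and \eqref{eq:Les},
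\[
\Lambda(M,P)-2\LE(M)=\big(\Lambda(Y')-2\LE(Y')\big)-\big(\Lambda(Y)-2\LE(Y)\big).
\]
If $b_1(M)\ge3$, both brackets vanish by induction. Let $b_1(M)=2$. The groups $H_2(Y)$ and $H_2(Y')$ are generated by surfaces in the exterior of $\ell$, where the adjoint bundles agree. So either both bundles are admissible or neither is, and the brackets are equal by Proposition \ref{Prop:b1}.
\end{proof}

Propositions \ref{Prop:inv}, \ref{Prop:b0}, \ref{Prop:b1} and \ref{Prop:b2} together prove the main theorem.

\section{An example}

For a rational homology sphere, $\Lambda(M,P)$ is independent of $P$, but the two sums which define it are not. Let $Q\subset SU(2)$ be the quaternion group of order eight, and let $M=S^3/Q$. Then $H_1(M)=\Z_2\oplus\Z_2$, and there are four $SO(3)$-bundles over $M$. All flat connections are non-degenerate, so we take $f=0$. Up to conjugation, the only homomorphism $Q\to SO(3)$ without a fixed vector is the adjoint of the inclusion $Q\subset SU(2)$, and it lives on the trivial bundle.

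The three non-trivial bundles are $\R\oplus N_\alpha$, where $\alpha$ is a non-trivial character of $Q$. They carry no irreducible flat connections, so their irreducible Floer homology vanishes. Each has four flat reductions, all with $N=N_\alpha$. The character $\alpha$ equals $-1$ on four elements of order four, and $1$ on the rest. Formula \eqref{eq:APS} gives $\rho(\alpha)=-1$. Hence $\Lambda=\frac14\cdot4\cdot(-1)=-1$, and $\LE(M)=-1/2$.

On the trivial bundle all four flat reductions are central, and the correction term is zero. The theorem therefore gives $\chi(I_*(M))=-1$. This time the whole count comes from the one irreducible representation $Q\subset SU(2)$. Thus the rho invariants of the abelian connections in one bundle detect the irreducible connection in another, together with the parity of its Floer grading.

\begin{thebibliography}{99}

\bibitem{AM} S.~Akbulut, J.~McCarthy, \textit{Casson's Invariant for Oriented Homology 3-Spheres: An Exposition.} Princeton Univ. Press, 1990.

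\bibitem{APS} M.~Atiyah, V.~Patodi, I.~Singer, \textit{Spectral asymmetry and Riemannian geometry. I, II, III}, Math. Proc. Cambridge Philos. Soc. \textbf{77} (1975), 43--69; \textbf{78} (1975), 405--432; \textbf{79} (1976), 71--99.

\bibitem{BZ} S.~Bai, B.~Zhang, \textit{Equivariant Cerf theory and perturbative $SU(n)$ Casson invariants}, arXiv preprint, 2020.

\bibitem{BH} H.~Boden, C.~Herald, \textit{The $SU(3)$ Casson invariant for integral homology 3-spheres}, J. Differential Geom. \textbf{50} (1998), 147--206.

\bibitem{BD} P.~Braam, S.~Donaldson, \textit{Floer's work on instanton homology, knots and surgery}. In: The Floer memorial volume, 195--256, Progr. Math. \textbf{133}, Birkh\"auser, 1995.

\bibitem{BL} J.~Br\"uning, M.~Lesch, \textit{On the $\eta$-invariant of certain nonlocal boundary value problems}, Duke Math. J. \textbf{96} (1999), 425--468.

\bibitem{BU} U.~Bunke, \textit{On the gluing problem for the $\eta$-invariant}, J. Differential Geom. \textbf{41} (1995), 397--448.

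\bibitem{CLM} S.~Cappell, R.~Lee, E.~Miller, \textit{Self-adjoint elliptic operators and manifold decompositions. Part III: Determinant line bundles and Lagrangian intersection}, Comm. Pure Appl. Math. \textbf{52} (1999), 543--611.

\bibitem{DM} A.~Daemi, M.~Miller Eismeier, \textit{Instantons and rational homology spheres}, arXiv:2210.14071.

\bibitem{DO} S.~Donaldson, \textit{Floer Homology Groups in Yang--Mills Theory.} Cambridge Univ. Press, 2002.

\bibitem{F1} A.~Floer, \textit{An instanton-invariant for 3-manifolds}, Comm. Math. Phys. \textbf{118} (1988), 215--240.

\bibitem{H1} C.~Herald, \textit{Legendrian cobordism and Chern--Simons theory on 3-manifolds with boundary}, Comm. Anal. Geom. \textbf{2} (1994), 337--413.

\bibitem{H2} C.~Herald, \textit{Flat connections, the Alexander invariant, and Casson's invariant}, Comm. Anal. Geom. \textbf{5} (1997), 93--120.

\bibitem{KM} P.~Kronheimer, T.~Mrowka, \textit{Knot homology groups from instantons}, J. Topol. \textbf{4} (2011), 835--918.

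\bibitem{LE} C.~Lescop, \textit{Global Surgery Formula for the Casson--Walker Invariant.} Ann. of Math. Studies \textbf{140}, Princeton Univ. Press, 1996.

\bibitem{MW} M.~Marcolli, B.-L.~Wang, \textit{Seiberg--Witten and Casson--Walker invariants for rational homology 3-spheres}, Geom. Dedicata \textbf{91} (2002), 45--58.

\bibitem{MM} M.~Mari\~no, G.~Moore, \textit{3-manifold topology and the Donaldson--Witten partition function}, Nucl. Phys. \textbf{B547} (1999), 569--598.

\bibitem{ME} M.~Miller Eismeier, \textit{Equivariant instanton homology}, arXiv:1907.01091.

\bibitem{MO} L.~Moser, \textit{Elementary surgery along a torus knot}, Pacific J. Math. \textbf{38} (1971), 737--745.

\bibitem{OH} T.~Ohtsuki, \textit{A polynomial invariant of rational homology 3-spheres}, Invent. Math. \textbf{123} (1996), 241--257.

\bibitem{PO} P.~Poudel, \textit{Lescop's invariant and gauge theory}, arXiv:1304.3070.

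\bibitem{SC} C.~Scaduto, \textit{Instantons and odd Khovanov homology}, J. Topol. \textbf{8} (2015), 744--810.

\bibitem{SS} C.~Scaduto, M.~Stoffregen, \textit{Klein-four connections and the Casson invariant for non-trivial admissible $U(2)$ bundles}, arXiv:1605.01016.

\bibitem{CT} C.~Taubes, \textit{Casson's invariant and gauge theory}, J. Differential Geom. \textbf{31} (1990), 547--599.

\bibitem{WA} K.~Walker, \textit{An Extension of Casson's Invariant.} Ann. of Math. Studies \textbf{126}, Princeton Univ. Press, 1992.

\bibitem{WS} A.~Wasserman, \textit{Equivariant differential topology}, Topology \textbf{8} (1969), 127--150.

\end{thebibliography}
\end{document}
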